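\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\def\a{\alpha} \def\b{\beta} \def\e{\varepsilon} \def\t{\theta}

\begin{document}
\title{Small fractional parts of polynomials of growing degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge k_0(\e)$. We show that
$\min_{1\le n\le N}\|\a_kn^k+\cdots+\a_1n\|\le kN^{-(4-\e)/k^2}$
for all real coefficients and every $N\ge1$. The inequality has no unspecified constant, and it is nontrivial for degrees as large as $(\log N/\log\log N)^{1/2}$. For large $k$ it strengthens theorems of Baker (2016) and Hu (2026), in which the degree is fixed. The main tool is the projection theorem of Gan, Guo, and Wang, applied in a dimension that does not depend on $k$.
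\end{abstract}

\maketitle

\section{Introduction}

Let $\|x\|$ be the distance from $x$ to the nearest integer, and put
\[
E_k(N):=\sup_{\a_1,\ldots,\a_k\in\R}\ \min_{1\le n\le N}\|\a_kn^k+\cdots+\a_1n\|.
\]
From the main conjecture for Vinogradov's mean value \cite{bdg}, Baker \cite{b16} deduced that
\begin{equation}\label{old}
E_k(N)\le C(k,\e)N^{-\mu_k+\e}
\end{equation}
with $\mu_k=1/(2k(k-1))$ for $k\ge8$. Here $\e>0$ is arbitrary and $C(k,\e)$ is not specified. Our object is a bound that has a better exponent and is uniform in $k$ and $N$ together.

\begin{thm}\label{thm1}
Let $0<\e<1$ and $k\ge k_0(\e)$. Then, for every $N\ge1$,
\[
E_k(N)\le k\,N^{-(4-\e)/k^2}.
\]
In particular, if $N$ is large, then $E_k(N)\le(\log N)^{-3}$ for all $k\le(\log N/\log\log N)^{1/2}$.
\end{thm}

\begin{thm}\label{thm2}
Let $0<\e<1$, $k\ge k_0(\e)$, $N\ge1$ and $\a_0,\ldots,\a_k\in\R$. Then either
\[
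\min_{1\le n\le N}\|\a_kn^k+\cdots+\a_1n+\a_0\|\le k\,N^{-(4-\e)/k^2},
\]
or there is a natural number $q\le N^4$ with $\|q\a_i\|\le N^{-(1-\e)i}$ for $s<i\le k$. Here $s$ depends only on $\e$.
\end{thm}

The uniformity lets us pass from polynomials to power series.

\begin{thm}\label{thm3}
Let $1<\gamma<3/2$. Let $f$ be entire and real on $\R$, with $f(0)=0$ and $|f(z)|\le\exp((\log|z|)^\gamma)$ for large $|z|$. Then, for large $N$,
\[
\min_{1\le n\le N}\|f(n)\|\le\exp\big(-\tfrac16(\log N)^{3-2\gamma}\big).
\]
\end{thm}

Earlier work may be summarized under three heads.
\medskip

(i) \emph{The exponent.} Before \cite{b16}, Wooley \cite{wool} had $\mu_k=1/(4k(k-2))$. Recently Hu \cite{hu} obtained \eqref{old} with $\mu_k=1/(k(k-1))$ for $k\ge6$. The degree is fixed in all three papers.
\medskip

(ii) \emph{The dependence on $k$.} Explicit forms of Vinogradov's mean value theorem were given by Ford \cite{ford} and Steiner \cite{st}. For moments of order $k^2$ their constants are at least $\exp(ck^3)$. The usual deduction of \eqref{old} from them therefore gives nothing once $k$ exceeds a multiple of $(\log N)^{1/3}$.
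\medskip

(iii) \emph{Entire functions.} Baker \cite{b84} showed that $f(n)$ is uniformly distributed modulo one when $f$ is transcendental and $\gamma<4/3$.
\medskip

The proof has two parts. In Section \ref{sec2} we show that there are few essentially different polynomials whose values stay away from the integers. We use the slow drift of two nearby polynomials, an idea familiar from the study of skew products \cite{fur} and unipotent flows. Lindenstrauss and Mohammadi \cite{lm} introduced restricted projection theorems into the latter subject. In Section \ref{sec3} we apply the result to the polynomials $f(t+dy)$. The use of the translates $f(t+y)$ goes back to Vinogradov, and a coincidence between two translates is the central step in \cite{hu}. Our last step uses the $q$-analogue of van der Corput's method \cite{hb,gr}.

One expects \eqref{old} to hold with an exponent independent of $k$. We have not been able to improve the order $k^{-2}$, nor to replace the factor $k$ in Theorem \ref{thm1} by an absolute constant. Both losses occur in the count \eqref{first} below. We obtain nothing new for small $k$.

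\section{Bounds for families of polynomials}\label{sec2}

In this section $0<\eta<1/10$, and $k$ is large in terms of $\eta$. We write $e(x)=e^{2\pi ix}$.

\begin{thm}\label{thm4}
Let $H\ge k^\eta$ be an integer, let $U=kH$, and let $U^k\le Y\le U^{k^2}$. Let $P_1,\ldots,P_M$ be real polynomials of degree at most $k$ such that
\[
\|P_i(y)\|>1/H\qquad(1\le i\le M,\ y\in\Z,\ 1\le y\le Y^2).
\]
If $M\ge U^{(1+10\eta)k^2/2}$, then there are $i\ne i'$ and an integer-valued polynomial $P$ of degree at most $k$ such that $|P_i-P_{i'}-P|\le Y$ on $[0,Y]$.
\end{thm}

A \emph{family} $\mc G$ is a finite nonempty list of real polynomials, with repetitions allowed. Its \emph{differences} are the polynomials $g-\tilde g$ with $g,\tilde g\in\mc G$. Its \emph{diameter} on an interval $J$ is the largest modulus on $J$ of a difference. We call $\mc G$ \emph{$H$-avoiding} on $J$ if there is a real function $c$ such that
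\[
\|c(y)+g(y)\|>1/H\qquad(g\in\mc G,\ y\in J\cap\Z).
\]
This property survives if one polynomial is subtracted from all the members. The \emph{oscillation} of a function on $J$ is its maximum minus its minimum.

We first quote the projection theorem. Identify $x\in\R^{j+1}$ with the polynomial $p(\t)=\sum_{i=0}^jx_i\t^i/i!$, and put
$\pi_\t p=(p(\t),p'(\t),\ldots,p^{(\nu-1)}(\t))$.

\begin{lem}[Gan, Guo, and Wang]\label{ggw}
Let $1\le\nu\le j$, $0<a'<a<\nu$ and $0<\delta<1$. Let $\mu$ be a probability measure on the unit ball of $\R^{j+1}$ that gives mass at most $Ct^a$ to every ball of radius $t$, for all $t>0$. Suppose that, for each $\t\in[-1,1]$, the set $\pi_\t(\operatorname{supp}\mu)$ can be covered by $W$ cubes of side $\delta$. Then $W\gg_{j,a,a',C}\delta^{-a'}$.
\end{lem}

This is \cite[Theorem 2.1]{ggw} for the curve $\Gamma(\t)=(\t,\ldots,\t^{j+1}/(j+1)!)$, where in each of the $\asymp1/\delta$ directions we take all the boxes that meet $\operatorname{supp}\mu$. Indeed $p^{(i)}(\t)=x\cdot\Gamma^{(i+1)}(\t)$. Thus $\pi_\t$ is the orthogonal projection on the $\nu$-th order tangent space, followed by a linear map that is bounded and has a bounded inverse.

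In the next lemma it is essential that the exponent $102\nu$ is independent of $j$.

\begin{lem}\label{short}
Let $\nu=\lceil102/\eta\rceil$, $j\ge\nu$ and $H\ge H_0(\eta,j)$. Let $J$ be an interval of length at least $H^{1+2\eta}$. Suppose that a family $\mc G$ of polynomials of degree at most $j$ is $H$-avoiding on $J$ and has diameter at most $H^{100}$ there. Then some subfamily with at least $H^{-102\nu}|\mc G|$ members has diameter at most $H^3$ on $J$.
\end{lem}

\begin{proof}
Implied constants may depend on $\eta$ and $j$. Map $J$ affinely onto $[-1,1]$, with variable $\t$, and regard the members as points of $\R^{j+1}$. They lie in a ball of radius $O(H^{100})$. Let $n(\rho)$ be the largest number of members in a ball of radius $\rho$, and put $a=\nu-1/(4\nu)$. Among the numbers $2^i/H$ $(i\ge0)$, choose $\rho$ to maximize $n(\rho)\rho^{-a}$. Then
\[
\rho\ll H^{100},\qquad n(\rho)\gg H^{-101\nu}|\mc G|.
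\]
It suffices to show that $\rho\le H^2$. Suppose that $\rho>H^2$.

Keep only the $n(\rho)$ members in an extremal ball, and subtract its centre from them. Put $\delta=1/(2\rho H)$. Let $\mu$ be the average, over these members $p$, of the uniform probability measure on the ball of radius $\delta$ about $p/(2\rho)$. By the choice of $\rho$, a ball of radius $t\ge\delta$ has mass at most $n(4\rho t)/n(\rho)\ll t^a$. A ball of radius $t<\delta$ has mass $\ll\delta^a(t/\delta)^{j+1}\le t^a$.

We claim that, for each $\t$, the points $\pi_\t p$ can be covered by
\begin{equation}\label{cover}
O\big((\rho H)^\nu H^{-\eta}\big)
\end{equation}
cubes of side $1/H$. Granting this, Lemma \ref{ggw} with $a'=\nu-1/(2\nu)$ gives $H^\eta\ll(\rho H)^{1/(2\nu)}\ll H^{\eta/2}$, a contradiction.

To prove the claim, put $R=\lfloor H^{1+\eta}/4\rfloor$. Since $|J|\ge H^{1+2\eta}$, we can find $R$ points $\t_i=\t_0+i\sigma$ that correspond to integers of $J$ and satisfy
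\[
|\t_i-\t|\le H^{-\eta}\quad(1\le i\le R),\qquad\sigma\ge H^{-1-2\eta}.
\]
(Take integers with common difference $\lfloor H^{-\eta}|J|/(4R)\rfloor$.) Sort the members into $O((\rho H)^{\nu-2})$ classes by fixing $p''(\t),\ldots,p^{(\nu-1)}(\t)$ to within $1/H$. Within a class, Taylor's formula determines $p(\t_i)-p(\t)-(\t_i-\t)p'(\t)$ with an error $O(H^{-1-2\eta}+\rho H^{-\nu\eta})$, which is less than $1/(4H)$. Hence there are numbers $c_i$, depending on the class, such that
\begin{equation}\label{lin}
\|c_i+u_0+(\t_i-\t)u_1\|>1/(2H)\qquad(1\le i\le R)
\end{equation}
whenever $(u_0,u_1)$ is within $1/(8H)$ of $(p(\t),p'(\t))$ for some $p$ in the class.

Put $u=u_0+(\t_0-\t)u_1$ and $v=\sigma u_1$. On $(\R/\Z)^2$ the events $\|c_i+u+iv\|\le1/(2H)$ are pairwise independent and have probability $1/H$. By Chebyshev's inequality, the probability that none occurs is at most $H/R\ll H^{-\eta}$. Since $\rho\sigma\ge1$, periodicity shows that the solutions of \eqref{lin} with $u_0,u_1\ll\rho$ have area $O(\rho^2H^{-\eta})$. The points $(p(\t),p'(\t))$ of one class are therefore covered by $O((\rho H)^2H^{-\eta})$ squares of side $1/H$. This proves \eqref{cover}.
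\end{proof}

On much longer intervals an elementary argument is available. We use the following fact \cite[Theorem 2.2]{b86}: if $U$ is a natural number and $\|x_i\|\ge1/U$ for $1\le i\le R$, then
\begin{equation}\label{large}
\sum_{h=1}^U\Big|\sum_{i=1}^Re(hx_i)\Big|>R/6.
\end{equation}
In the rest of this section implied constants are absolute.

\begin{lem}\label{long}
Let $U\ge\max(k,H)$ be an integer, and let $J$ be an interval of length at least $U^5$. Suppose that a family $\mc G$ of polynomials of degree at most $k$ is $H$-avoiding on $J$, and that $|w'|\le1/(2U)$ on $J$ for each difference $w$. Then there are a subinterval $J'$ of length $U^{-5}|J|$ and a subfamily with at least $U^{-8}|\mc G|$ members whose differences have oscillation at most $2$ on $J'$.
\end{lem}

\begin{proof}
By \eqref{large} and Cauchy's inequality,
\[
\sum_{h=1}^U\Big|\sum_{g\in\mc G}e(hg(y))\Big|^2\ge\frac{|\mc G|^2}{36U}\qquad(y\in J\cap\Z).
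\]
Sum over $y$ and expand the square. The mean over pairs $(g,\tilde g)$ of
\[
\max_{1\le h\le U}\Big|\sum_{y\in J}e(hw(y))\Big|,\qquad w=g-\tilde g,
\]
is at least $|J|/(72U^2)$. Since $U$ is large, this maximum is at least $|J|U^{-3}$ for a proportion at least $U^{-3}$ of the pairs.

For such a pair, split $J$ into at most $3k$ intervals on each of which $w'$ is monotonic and either $|w'|\le U^5/|J|$ throughout or $|w'|\ge U^5/|J|$ throughout. By the Kusmin--Landau inequality \cite[Theorem 2.1]{gk}, each interval of the second kind contributes $O(|J|U^{-5})$ to the sum. So some interval of the first kind has length at least $|J|/(6U^4)-1\ge2|J|U^{-5}$. It contains one of the $U^5$ equal parts of $J$, and $w$ has oscillation at most $1$ on that part. Now fix the part and $\tilde g$ by the box principle.
\end{proof}

The last lemma extends a bound beyond the end of an interval. Near the endpoint, the effective degree is controlled by the size of the polynomial, however large $k$ may be. We use Bernstein's inequality $|p(z)|\le|z+\sqrt{z^2-1}|^k\max_{[-1,1]}|p|$ in the form
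\begin{equation}\label{bern}
|w(z)|\le e^{2ku}\max_{[0,L]}|w|\qquad(\deg w\le k,\ u>0,\ |z-L|\le L\sinh^2u).
\end{equation}

\begin{lem}\label{ext}
Let $b$ exceed a suitable absolute constant, and let $L>0$ and $e^{-b/10}\le\omega<1$. Put $\kappa=e^{-400}$ and
\[
n=\min\Big(k,\Big\lfloor\frac b{100}\Big\rfloor\Big),\quad
m=\Big\lceil\frac{30n}{b}\log\frac1\omega\Big\rceil,\quad
X=\kappa L\sinh^2\frac b{2k}.
\]
Divide $I=[L,L+X]$ into $m$ equal parts. Let $w$ be a real polynomial of degree at most $k$ with $|w|\le e^b$ on $[0,L]$.
\begin{enumerate}
\item[(a)] We have $|w(z)|\le e^{2b}$ for complex $z$ with $|z-L|\le X/\kappa$.
\item[(b)] Suppose that each part of $I$ contains an interval of length $\omega X/m$ on which $w$ has oscillation at most $e^{b/10}$. Then $w$ has oscillation at most $e^b/2$ on $I$.
\end{enumerate}
\end{lem}

We note for later use that $m\le3n$ and
\begin{equation}\label{gain}
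X\ge\kappa L/k^2,\qquad bn/k^2\ll\log(1+X/L)\le b/k.
\end{equation}
The lower bound for the logarithm holds because $\log(1+\kappa\sinh^2u)\gg\min(u,u^2)$.

\begin{proof}
Part (a) is a case of \eqref{bern}. For (b), call the intervals $J_1,\ldots,J_m$. We first show that every polynomial $p$ of degree at most $n$ satisfies
\begin{equation}\label{remez}
\max_I|p|\le e^{9n}\omega^{-3n/m}\max_{J_1\cup\cdots\cup J_m}|p|.
\end{equation}
Rescale so that $I=[0,1]$. On factorizing $p$, we see that it is enough to prove, for each complex $z$, that the mean of $\log|y-z|$ over $y\in\bigcup J_i$ is at least
\[
\log(1+|z|)-9-(3/m)\log(1/\omega).
\]
If $|z|\ge2$, this follows from $|y-z|\ge(1+|z|)/3$. If $|z|<2$, let $x$ be the point of $I$ nearest to $z$, and suppose that it lies in the $i_0$-th part. Then $|y-z|\ge|y-x|$. For $|i-i_0|\ge2$ we have $|y-x|\ge(|i-i_0|-1)/m$ on $J_i$. On each of the at most three other $J_i$, the mean of $\log|y-x|$ is at least $\log(\omega/(2em))$. The overall mean is thus at least
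\[
\frac2m\log\frac{m!}{m^m}+\frac3m\log\frac{\omega}{2em}\ge-7.1-\frac3m\log\frac1\omega.
\]
Since $\log3<1.1$, this proves \eqref{remez}.

Let $w^*$ be the Taylor polynomial of $w$ of degree $n$ at $L$. If $n=k$, then $w^*=w$. Otherwise (a) gives $|w-w^*|\le2e^{2b}\kappa^{b/100}\le1$ on $I$. By Markov's inequality,
\[
|(w^*)'|\le2n^2(e^{b/10}+2)\,m/(\omega X)\quad\text{on each }J_i.
\]
Apply \eqref{remez} to $(w^*)'$. Each of $e^{9n}$, $\omega^{-3n/m}$ and $\omega^{-1}$ is at most $e^{b/10}$. Hence the oscillation of $w$ on $I$ is $O(b^3e^{2b/5})$, which is at most $e^b/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Choose $\Lambda\ge200$ large in terms of $\eta$, then $0<\xi\le\eta$ small in terms of $\eta$ and $\Lambda$, and put $j=\lceil102/\xi\rceil$. Both $k$ and $H$ are large in terms of these numbers. We shall pass repeatedly to subfamilies. The \emph{cost} of passing from $\mc G$ to $\mc G'$ is $\log(|\mc G|/|\mc G'|)$.

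Write each $P_i$ in the basis $\binom yl$ $(0\le l\le k)$ and replace its coordinates by their fractional parts. This changes $P_i$ by an integer-valued polynomial, and the resulting family is $H$-avoiding on $[1,Y^2]$. It suffices to find a subfamily with two or more members and diameter at most $Y$ on $[0,Y]$.

Put $L_0=k^2H^{1+4\eta}$. On $[0,L_0]$ we have $|\binom yl|\le L_0^l/l!$. Divide the range of the $l$-th coordinate into $\lceil(k+1)L_0^l/l!\rceil$ equal intervals. The box principle gives a subfamily of diameter at most $1$ on $[0,L_0]$, at a cost of at most
\begin{equation}\label{first}
\tfrac12k(k+1)\log(L_0/k)+O(k^2)\le\tfrac12(1+5\eta)k^2\log U.
\end{equation}

We now lengthen the interval by \emph{steps} of the following kind. Suppose that the family has diameter at most $e^b$ on $[0,L]$, and use the notation of Lemma \ref{ext}. For each of the $m$ parts of $I$ in turn, we pass to a subfamily whose differences satisfy the hypothesis of Lemma \ref{ext}(b) on that part. We then keep at least half of the members, chosen so that their values at $L$ differ by at most $e^b/2$. The new family has diameter at most $e^b$ on $[0,L+X]$. Every step will have $L<Y$ and $e^b\le L^{40}$, so $I\subset[1,Y^2]$ by \eqref{gain}.
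\medskip

\emph{Steps with $L_0\le L<U^\Lambda$.} Take $b=40\log H$ and $\omega=H^{-\xi}$. Then $m\le\xi n+1\le2\xi n$. In a given part of $I$ choose any interval $J$ of length $\omega X/m$. By \eqref{gain},
\[
|J|\ge\kappa H^{1+3\eta}/b\ge(2H)^{1+2\eta}.
\]
Fix a member $g_0$, and for each member $g$ form the Taylor polynomial of $g-g_0$ of degree $j$ at the centre of $J$. By Lemma \ref{ext}(a), the error on $J$ is at most $H^{80}\omega^j\le H^{-2}$. These Taylor polynomials thus form a $2H$-avoiding family of diameter at most $H^{100}$ on $J$. Apply Lemma \ref{short} with $2H$ in place of $H$. At a cost $O(\nu\log H)$, we obtain a subfamily whose differences have oscillation at most $H^4=e^{b/10}$ on $J$.

One step therefore costs $O(\nu\xi n\log H)$. By \eqref{gain} there are $O(\Lambda k^2\log U/(bn))$ such steps. Their total cost is $O(\nu\xi\Lambda k^2\log U)$, which is at most $\eta k^2\log U$ by the choice of $\xi$.
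\medskip

\emph{Steps with $U^\Lambda\le L<Y$.} Take $b=\frac14\log L$ and $\omega=U^{-5}$. Since $\Lambda\ge200$, we have $\omega\ge e^{-b/10}$, and $b$ is at least as large as at any earlier step. By Lemma \ref{ext}(a), Cauchy's estimate and \eqref{gain}, each difference satisfies
\[
|w'|\le L^{1/2}/X\le1/(2U)\quad\text{on }I.
\]
Also $X/m\ge U^5$. So Lemma \ref{long} applies to each part of $I$, and one step costs $O(m\log U)$.

Consider the steps with $\ell\le\log L<2\ell$, and put $n_\ell=\min(k,\ell)$. By \eqref{gain} there are $O(k^2/n_\ell)$ of them, and each has $m\ll1+n_\ell\ell^{-1}\log U$. Together they cost
\[
\ll\big(k+k^2\ell^{-1}\log U\big)\log U.
\]
Sum over $\ell=2^i\Lambda\log U\le k^2\log U$, where $i\ge0$. The total is
\[
\ll(k\log k+k^2/\Lambda)\log U,
\]
which is at most $\eta k^2\log U$ by the choice of $\Lambda$.
\medskip

We arrive at a family of diameter at most $Y$ on $[0,Y]$. The whole cost is at most $\frac12(1+9\eta)k^2\log U$, so at least two members remain.
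\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3}}\label{sec3}

We begin by treating Theorems \ref{thm1} and \ref{thm2} together. Let $f(x)=\a_kx^k+\cdots+\a_0$, put $\eta=\e/200$, and let $k$ be large in terms of $\eta$. We may suppose that $kN^{-(4-\e)/k^2}<1$. Then
\begin{equation}\label{Nlarge}
N>k^{k^2/4}.
\end{equation}
Thus any factor $\exp(O_\eta(k^2))$, such as $k!^2$, is smaller than any fixed positive power of $N$. We use this freely. Put
\[
H=\big\lceil k^{-1}N^{(4-\e/2)/k^2}\big\rceil,\qquad\text{so that}\qquad k^\eta\le H\le N^{4/k^2}.
\]
If the first alternative of Theorem \ref{thm2} fails, then
\begin{equation}\label{avoid}
\|f(n)\|>1/H\qquad(1\le n\le N).
\end{equation}
We assume \eqref{avoid} from now on. Put
\[
Y=N^\eta,\quad D=\lceil N^{1-3\eta}\rceil,\quad r=\lceil2/\eta\rceil,\quad\b_i=k!\,\a_i.
\]
With $U=kH$ we have $U^k\le Y\le U^{k^2}$ and $U^{(1+10\eta)k^2/2}\le N^{2-20\eta}$.

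Consider integer points $(t,d)$ with $1\le t\le D$ and $2^{-r}D\le d\le D$. We say that $(t,d)$ and $(t',d')$ are \emph{linked} if the coefficients $c_l$ of $y^l$ in $k!\,(f(t+dy)-f(t'+d'y))$ satisfy
\begin{equation}\label{link}
\|c_l\|\le NY^{-l}\qquad(1\le l\le k).
\end{equation}
Since $t+dY^2\le N$, Theorem \ref{thm4} applies to the polynomials $f(t+dy)$. If $P$ is integer-valued of degree at most $k$, then $k!\,P\in\Z[y]$. A polynomial of degree at most $k$ that is bounded by $Y$ on $[0,Y]$ is bounded by $6^kY$ on $|z|\le Y$, by \eqref{bern} and symmetry, so its $l$-th coefficient is at most $6^kY^{1-l}$ in modulus. Hence any set of at least $N^{2-20\eta}$ points contains two distinct linked points. By Tur\'an's theorem, every set $\mc V$ of points contains at least
\begin{equation}\label{turan}
|\mc V|^2N^{-2+20\eta}
\end{equation}
ordered linked pairs, where each point counts as linked to itself.

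We say that $d,d'$ (possibly equal) are \emph{doubly linked} if $(t_1,d)$ is linked to $(t_1',d')$ and $(t_2,d)$ to $(t_2',d')$, for some $t_1,t_2,t_1',t_2'$ with
\begin{equation}\label{v}
v:=d(t_1'-t_2')-d'(t_1-t_2)\ne0.
\end{equation}
Note that $k|v|\le2kD^2\le N^2$.

\begin{lem}\label{double}
Every set $\mc D$ of at least $N^{1-10\eta}$ integers in $[2^{-r}D,D]$ contains a doubly linked pair.
\end{lem}

\begin{proof}
Suppose not. For given $d,d'\in\mc D$, all links then have the same value of $dt'-d't$, so there are at most $2^{r+1}\gcd(d,d')$ of them. Now $\sum_{d'\le D}\gcd(d,d')\le D\tau(d)$, where $\tau$ is the divisor function. Thus \eqref{turan} gives
\[
D^2|\mc D|^2N^{-2+20\eta}\le N^\eta D|\mc D|.
\]
This forces $|\mc D|\le N^{1-16\eta}$.
\end{proof}

\begin{lem}\label{prod}
Let $\mc P$ be a set of more than $2r$ primes in $(Z/2,Z]$. Let $i$ be a natural number, $V\ge1$, and $2\delta V^{2^r}Z^i<1$. Suppose that for at least half of the tuples in $\mc P^r$ there is a natural number $u\le V$ with $\|u(p_1\cdots p_r)^i\b\|\le\delta$. Then there is a natural number $w\le V^{2^r}$ with
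\[
\|w\b\|\le\delta V^{2^r}(Z/2)^{-ri}.
\]
\end{lem}

\begin{proof}
Put $\delta_l=\delta V^{2^l-1}(Z/2)^{-li}$. Call a tuple of length $r-l$ good if $\|u(p_1\cdots p_{r-l})^i\b\|\le\delta_l$ for some natural number $u\le V^{2^l}$. Suppose that a tuple of length $r-l-1$ has good extensions by two primes $p\ne p'$, and put $x=(p_1\cdots p_{r-l-1})^i\b$. There are integers $a,a'$ and $1\le u,u'\le V^{2^l}$ with
\[
|up^ix-a|\le\delta_l,\qquad|u'p'^ix-a'|\le\delta_l.
\]
Then $|au'p'^i-a'up^i|\le2\delta_lV^{2^l}Z^i<1$. Hence $p^i\mid au'$ and $\|uu'x\|\le u'\delta_lp^{-i}\le\delta_{l+1}$, so the shorter tuple is good. The proportion of good tuples therefore falls by at most $1/|\mc P|$ when the length falls by one. It follows that the empty tuple is good.
\end{proof}

Let $S(j,C)$ be the statement that there are integers $a_i$ and $1\le Q\le N^C$ with
\[
\b_i=a_i/Q+\t_i,\qquad|\t_i|\le N^C(DY)^{-i}\qquad(j<i\le k).
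\]

\begin{lem}\label{ind}
Let $C\ge1$, and let $j\le k$ be large in terms of $C$ and $\eta$. Suppose that $S(j,C)$ holds, and put $A(x)=\sum_{i>j}a_ix^i$.
\begin{enumerate}
\item[(a)] $S(j-1,2C+4+2^{r+1})$ holds.
\item[(b)] If $(t,d)$ and $(t',d')$ are linked, then the coefficients of $y^l$ in $A(t+dy)$ and $A(t'+d'y)$ are congruent modulo $Q$ for all $l>j$.
\item[(c)] $S(j+1,3)$ holds.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Multiply \eqref{link} by $Q$, for $l=j$ and $l=j-1$. The terms with $i>j$ contribute to $Qc_l$ an integer and an error of at most $k2^kN^{2C}Y^{-j}$. So, for every link, both
\[
Q\b_j(d^j-d'^j)\quad\text{and}\quad jQ\b_j(td^{j-1}-t'd'^{j-1})+Q\b_{j-1}(d^{j-1}-d'^{j-1})
\]
are within $N^{2C+2}Y^{-j}$ of integers. For a doubly linked pair, subtract the two instances of the second expression to remove $\b_{j-1}$. With $\sigma=t_1-t_2$ and $\sigma'=t_1'-t_2'$ we have
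\[
\sigma'(d^j-d'^j)-d'(\sigma d^{j-1}-\sigma'd'^{j-1})=vd^{j-1}.
\]
It follows that
\[
\|jvd^{j-1}Q\b_j\|\le\delta:=N^{2C+3}Y^{-j},\qquad1\le j|v|\le N^2.
\]
By Lemma \ref{double}, such a $v$ exists for all but at most $N^{1-10\eta}$ of the integers $d\in[2^{-r}D,D]$.

Let $Z=D^{1/r}\le Y^{1/2}$, and let $\mc P$ consist of all primes in $(Z/2,Z]$. We have $|\mc P|^r\gg_rD(\log N)^{-r}$, and each $d$ is the product of at most $r!$ tuples. So Lemma \ref{prod} applies with $\b=Q\b_j$, $i=j-1$ and $V=N^2$; its condition on $\delta$ holds because $j$ is large. We obtain $w\le N^{2^{r+1}}$ with
\[
\|wQ\b_j\|\le N^{2C+3+2^{r+1}}\,2^{rk}D\,(DY)^{-j}.
\]
As $2^{rk}D\le N$, this proves (a), with denominator $wQ$.

(b) Put $\Theta(x)=\sum_{i>j}\t_ix^i$, and let $l>j$. Then $c_l$ is the sum of a fraction with denominator $Q$, coming from $A$, and the $l$-th coefficient $c_l^*$ of $\Theta(t+dy)-\Theta(t'+d'y)$. We have $|c_l^*|\le N^{C+1}Y^{-l}$ and $Y^j>N^{2C+2}$. By \eqref{link} the fraction must be an integer. This proves (b), and shows also that
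\begin{equation}\label{real}
|c_l^*|\le NY^{-l}\qquad(l>j).
\end{equation}

(c) Let $\mc D$ be the set of primes in $[D/2,D]$ that do not divide $Q$. Then $|\mc D|\ge DN^{-\eta}$, so $\mc D$ contains a doubly linked pair $d,d'$. Write $\Delta_up(x)=p(x+u)-p(x)$. For $\deg p\le k$ we have the identity
\begin{equation}\label{log}
up'=\sum_{l=1}^k\frac{(-1)^{l-1}}l\,\Delta_u^lp.
\end{equation}

Let $\equiv$ denote congruence modulo $Q$ of all coefficients of degree greater than $j$. This relation is preserved by affine substitutions over $\Z/Q\Z$, where $d$ and $d'$ are units. By (b),
\[
A(dy+t_1-dt_1'/d')\equiv A(d'y)\equiv A(dy+t_2-dt_2'/d').
\]
Hence $A(x+v/d')\equiv A(x)$, and on repeating the shift $d'$ times we get $\Delta_vA\equiv0$. By \eqref{log}, $k!\,vA'\equiv0$. The fractions $a_i/Q$ with $i>j+1$ therefore have the common denominator $k!^2|v|\le N^3$.

We treat $\Theta$ in the same way, using the seminorm $[p]=\sum_{l>j}|p_l|Y^l$ of $p=\sum_{l\le k}p_ly^l$. For $|u|\le2^{r+1}$,
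\[
[\Delta_up]\le\big((1+|u|/Y)^k-1\big)[p]\le[p],
\]
so a shift by $u$ at most doubles $[p]$. Put $\phi(y)=\Theta(dy)$. By \eqref{real},
\[
\big[\phi(y+t_h/d-t_h'/d')-\Theta(d'y)\big]\le2kN\qquad(h=1,2).
\]
Subtracting and shifting again, we get $[\Delta_u\phi]\le8kN$, where $u=v/(dd')$ and $D^{-2}\le|u|\le2^{r+1}$. Now \eqref{log} gives $[\phi']\le8k^2ND^2$. For $i>j+1$ this yields
\[
|\t_i|\le8k^2ND^2Y(dY)^{-i}\le N^3(DY)^{-i}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The statement $S(k,3)$ is empty. If $S(j,3)$ holds and $j$ is large in terms of $\eta$, then two applications of Lemma \ref{ind}(a) and one of Lemma \ref{ind}(c) give $S(j-1,3)$. So there is an integer $s=s(\eta)\ge12/\eta$ such that $S(s-1,3)$ holds and Lemma \ref{ind} applies with $j=s-1$, $C=3$. With $q=k!\,Q\le N^4$ we have
\[
\|q\a_i\|\le N^6(DY)^{-i}\le N^{-(1-3\eta)i}\qquad(s<i\le k).\qedhere
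\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\a_0=0$. We must derive a contradiction from \eqref{avoid}. Keep the data $s,Q,a_i,\t_i$ of the preceding proof. Let $Q_0\le N^3$ be the least common denominator of the $a_i/Q$ with $i>s$. For a prime $p\mid Q_0$, let $i(p)>s$ be the largest $i$ for which $a_i/Q$ is not $p$-integral.

Let $R$ be the product of the primes $p\mid Q_0$ with $p>k^{1/\eta}$. We first show that
\begin{equation}\label{rad}
R\le2DN^{-5\eta}.
\end{equation}
Consider the points $(t,d)$ with $\gcd(d,Q)=1$. There are at least $D^2N^{-\eta}$ of them. By \eqref{turan}, one of them, say $(t,d)$, is linked to at least $N^{13\eta}$ such points $(t',d')$. Let $p\mid R$ and $i=i(p)$. The coefficient of $y^i$ in Lemma \ref{ind}(b) gives $d'^i\equiv d^i\pmod p$, which leaves at most $k\le p^\eta$ classes for $d'$ modulo $p$. If $(t',d')$ and $(t'',d')$ are both linked to $(t,d)$, the coefficient of $y^{i-1}$ gives $p\mid id'^{i-1}(t'-t'')$, so that $t'\equiv t''\pmod p$. Hence
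\[
N^{13\eta}\le R^\eta(1+D/R)^2\le N^{3\eta}(1+D/R)^2,
\]
and \eqref{rad} follows.

Let $Q_1$ be the product of those prime powers $p^a\,\|\,Q_0$ for which $16k^2<p\le k^{1/\eta}$ and $a<s$. Put
\[
q_0=k!\prod_{p^a\|Q_0/Q_1}p^{\lceil a/s\rceil},\qquad T=\lfloor N^{3\eta}\rfloor.
\]
In this product either $\lceil a/s\rceil\le2a/s$, or the exponent is $1$ and $p\le16k^2$ or $p\mid R$. So $q_0\le k!\,4^{16k^2}Q_0^{2/s}R\le N^\eta R$, and $q_0T\le D$ by \eqref{rad}. For $i>s$, the number $q_0^i$ is divisible by $k!\,Q_0/Q_1$. Also $\sum_{i>s}|\t_i|D^i\le1/N$. Thus, for $1\le y\le T$, the value $f(q_0y)$ is within $1/N$ of
\[
\psi(y)=f_0(y)+B(y)/Q_1,
\]
where
\[
f_0(y)=\sum_{i=1}^s\a_i(q_0y)^i,\qquad B(y)=Q_1\sum_{i>s}\frac{a_i(q_0y)^i}{k!\,Q}\in\Z[y].
\]
If $p\mid Q_1$, then $p\nmid q_0$, so the highest coefficient of $B/Q_1$ that is not $p$-integral has degree $i(p)$. By \eqref{avoid},
\begin{equation}\label{psi}
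\|\psi(y)\|>1/(2H)\qquad(1\le y\le T).
\end{equation}

Suppose first that $Q_1\le N^\eta$. Apply \eqref{old}, in the fixed degree $s$, to $f_0(Q_1y)$. This gives $1\le y\le N^\eta$ with $\|\psi(Q_1y)\|\ll_sN^{-\eta/(2s^2)}$. Since $H\le N^{4/k^2}$ and $k$ is large, this contradicts \eqref{psi}.

Now let $Q_1>N^\eta$. Each prime power dividing $Q_1$ is at most $k^{s/\eta}\le N^{\eta/2}$. Grouping these greedily, we may write $Q_1=m_0m_1\cdots m_s$ with pairwise coprime factors $m_l\le N^\eta$ and with $m_0>N^{\eta/2}$. Write $\E$ for an average. By \eqref{large} and \eqref{psi}, there is $1\le h\le2H$ with $|\E_{y\le T}\,e(h\psi(y))|\ge1/(12H)$.

For any real function $\chi$ and $1\le l\le s$, shifting $y$ and using Cauchy's inequality gives
\[
|\E_{y\le T}\,e(\chi(y))|^2\le\E_{1\le u,u'\le m_0}\big|\E_{y\le T}\,e(\Delta_{(u-u')m_l}\chi(y))\big|+O(N^{-\eta}).
\]
We apply this for $l=1,\ldots,s$ in turn, noting that $u-u'$ is uniformly distributed modulo $m_0$. Write $B/Q_1=\sum_{l=0}^sB_l/m_l$ with $B_l\in\Z[y]$. The $s$ differences reduce $f_0$ to a constant, and they remove $B_l/m_l$ modulo one for $l\ge1$. What remains has period $m_0$. Therefore
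\begin{equation}\label{vdc}
(12H)^{-2^s}\le\E_{h_1,\ldots,h_s}\Big|\E_y\,e\Big(\frac{h\,\Delta_{h_1m_1}\cdots\Delta_{h_sm_s}B_0(y)}{m_0}\Big)\Big|+O_s(N^{-\eta}),
\end{equation}
where $y$ and the $h_l$ run modulo $m_0$.

By the Chinese remainder theorem, the average in \eqref{vdc} is a product of factors, one for each prime $p\mid m_0$. If $p\nmid hh_1\cdots h_s$, the coefficient of $y^{i(p)-s}$ in the phase is not $p$-integral. The local average over $y$ then has the same modulus as $\E_{y\bmod p^a}\,e(G(y)/p^a)$, for some $a\ge1$ and some $G\in\Z[y]$ of degree at most $k$ that is nonconstant modulo $p$. If $a=1$, this modulus is at most $kp^{-1/2}$ by Weil's bound. If $a\ge2$, only those $y$ with $p\mid G'(y)$ contribute, and it is at most $k/p$. In both cases it is at most $1/4$. So the factor belonging to a prime $p\nmid h$ is at most $1/4+s/p\le1/2$.

The number $m_0$ has at least $\eta^2\log N/(2s\log k)$ distinct prime factors, and at most $\log_2(2H)$ of them divide $h$. Thus \eqref{vdc} gives
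\[
(12H)^{-2^s}\le2HN^{-c/\log k}+O_s(N^{-\eta})
\]
with $c=c(\eta)>0$. In view of $H\le N^{4/k^2}$ and \eqref{Nlarge}, this is false for large $k$.

The last assertion of the theorem follows on taking $\e=1/2$, since $E_k(N)$ is nondecreasing in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Write $f(z)=\sum_{i\ge1}\a_iz^i$ and take $k=\lceil4(\log N)^{\gamma-1}\rceil$. Cauchy's estimate on $|z|=N^2$ gives
\[
\sum_{i>k}|\a_i|N^i\le\exp\big((2\log N)^\gamma\big)N^{-k}\le1/N.
\]
By Theorem \ref{thm1}, $\min_{1\le n\le N}\|f(n)\|\le kN^{-3/k^2}+1/N$ for large $N$. Since $3/16>1/6$, the stated bound follows.
\end{proof}

\end{document}
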